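# The Spherical Bernstein Problem in Almost Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each sufficiently large integer $p$, and for all $q$ that are large depending on $p$, we construct an embedded minimal hypersphere in the round sphere $\mathbf S^{pq}$ that is not an equator. Thus Chern's spherical Bernstein problem has a negative answer in a set of dimensions of density one, and in particular in infinitely many odd dimensions.

**Keywords.** Minimal hypersurface, spherical Bernstein problem, continuity method.

**Contents.** 1. Introduction. 2. Overview. 3. The Hsiang–Lawson Reduction. 4. Caps. 5. Vases. 6. Behavior as $q\to\infty$. 7. Existence.

## 1. Introduction

In 1970, Chern [Ch] asked whether a minimal hypersurface of $\mathbf S^N$ that is embedded and diffeomorphic to $\mathbf S^{N-1}$ must be an equator. For $N=3$, the answer is yes [Al, Ca]. In the other direction, Hsiang [H1, H2] and Tomter [To] proved the following (see also [HS]):

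**Theorem.** *If $N$ is $5$, $7$, or an even integer $\ge4$, then $\mathbf S^N$ contains an embedded minimal hypersphere that is not an equator.*

Those examples have cohomogeneity one. In high dimensions, they depend on isoparametric families with four principal curvatures in the equator, and such families exist only for even $N$. As far as we know, no example has been found in any odd dimension $N\ge9$.

The examples in this paper do not have cohomogeneity one, and they exist regardless of parity. We prove:

**Theorem 1.1.** *There is a $p_0$, and for each integer $p\ge p_0$ there is a $q_0(p)$, such that the following hold.*

1. *If $p\ge p_0$, $q\ge q_0(p)$, and $N=pq$, then $\mathbf S^N$ contains a smoothly embedded minimal hypersurface $M$ that is diffeomorphic to $\mathbf S^{N-1}$ and is not an equator.*
2. *$M$ is invariant under the group $G$ generated by $O(q)^p$ and by the permutations of the factors of $(\mathbf R^q)^p$.*
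3. *The dimensions $N$ in (1) have natural density one. In particular, they include almost all odd numbers.*

In §4–§5, we construct a model for the part of $M$ that is not a graph over the equator. In §6, we treat the part that is a graph. The two are joined in §7.

The method has parallels with Ilmanen and White's work on fattening in mean curvature flow [IW]. They consider a connected family of surfaces that can degenerate in two ways, called thin and thick. Both behaviors are open, so some member of the family is critical. They control that member through the sign of a Jacobi field that comes from translation, and they obtain a rotationally invariant limit by letting the symmetry group grow. Our proof has analogs of these three ingredients, though no flow, and the dimension plays the role that the genus plays for them. We borrow their terms thin and thick.

Shooting arguments for profile curves are classical [H1, To, An], and our profile is of the oscillating kind found by Hsiang and Tomter. The passage from spheres of high dimension to Gaussian weights is the Poincaré limit [Mc]. For recent work on Chern's problem in $\mathbf S^4$ by min-max methods, see [WWZ].

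Theorem 1.1 does not settle Chern's problem in every dimension. We give no bounds on $p_0$ or $q_0$, and we obtain nothing for prime $N$. See Remark 7.3.

## 2. Overview

Fix an integer $p\ge4$, and let
$$m=p-2,\qquad V=\{X\in\mathbf R^p:\ X_1+\dots+X_p=0\},\qquad r=|X|.$$
Thus $\dim V=m+1$. The symmetric group $S_p$ acts on $V$.

We shall see that, near the largest orbit of $O(q)^p$ and for large $q$, the invariant minimal hypersurfaces of $\mathbf S^{pq}$ resemble hypersurfaces of $V\times\mathbf R$ that are stationary for the weighted area
$$\int e^{-|X|^2-y^2/2}.\tag{2.1}$$
The equator corresponds to the hyperplane $\{y=0\}$. The functional (2.1) is invariant under all of $O(V)$, although $\mathbf S^{pq}$ has no such symmetry. Hence we may look for hypersurfaces of revolution.

Let $r_0=\sqrt{m/2}$, and let $U(r)=r^2-m\log r+c$, where $c$ is chosen so that the minimum value $U(r_0)$ is $0$. Parametrize a profile curve by arclength $s$. It is stationary for (2.1) if and only if
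$$r_s=b:=\cos\alpha,\qquad y_s=a:=\sin\alpha,\qquad \alpha_s=\kappa:=U'(r)\,a-y\,b.\tag{2.2}$$
The plane $\{y=0\}$ and the cylinder $\{r=r_0\}$ are solutions.

For $d>0$, let $\Gamma_d$ be the solution that leaves the axis at $(r,y)=(0,-d)$ with $\alpha=0$. We call it a **cap**. The corresponding hypersurface is smooth at the axis and depends smoothly on $d$, and $\kappa(0)=d/(m+1)>0$.

We say that $\Gamma_d$ is **upright** as long as $r>0$ and $0<\alpha<\pi$. A **turning point** is a point of the upright part at which $\alpha=\pi/2$. The first turning point is the **bulb**, and the second is the **neck**.

**Definition 2.1.** Suppose that $\Gamma_d$ has a neck. Just after the neck, $0<\alpha<\pi/2$. We say that $d$ is

- **thin** if $\alpha$ leaves the interval $(0,\pi/2)$ through $\pi/2$,
- **thick** if $\alpha$ leaves it through $0$, and
- **critical** if $\alpha$ never leaves it.

If $d$ is critical, we call the hypersurface generated by $\Gamma_d$ a **vase**.

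A thin cap turns back toward the axis, and a thick cap folds over. A vase is closed at the bottom, bulges, narrows, and then flares out forever. It is diffeomorphic to $V$.

**Theorem 2.2.** *Suppose that $p$ is sufficiently large. Then there are $0<d_0\le d_1$ such that every $d\in[d_0,d_1]$ is critical, $d_0$ is a limit of smaller thick values, and $d_1$ is a limit of larger thin values. For $d\in[d_0,d_1]$, the bulb lies in $\{r^2<m+3\}$.*

To obtain $M$, we replace a small tube in the equator by a perturbed vase times $(\mathbf S^{q-1})^p$. This does not change the topology. Outside the tube, $M$ is a graph over the equator with small slope.

The possible obstructions to the perturbation are the Jacobi fields of the vase, and we sort them by spherical harmonics on $V$. Degrees $1$ and $2$ are excluded by the symmetry $S_p$. Degrees $\ge3$ are excluded by the sign of the translation field (Theorem 5.2). In degree $0$, one real obstruction remains. It is positive for thin $d$ and negative for thick $d$ (Lemma 7.1). Those signs persist for large finite $q$, so the obstruction vanishes somewhere between.

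## 3. The Hsiang–Lawson Reduction

We use the following theorem of Hsiang and Lawson [HL]. Suppose that a compact group acts isometrically on a Riemannian manifold. Then an invariant hypersurface made up of principal orbits is minimal if and only if its quotient is stationary for area weighted by the volume of the orbits.

Let $N=pq$ and $n=p(q-1)$. Write points of $\mathbf R^N$ as $x=(x_1,\dots,x_p)$ with $x_i\in\mathbf R^q$. Let $S$ be the unit sphere of $\mathbf R^N$ **with its metric multiplied by $n$**. Define $X:S\to V$ by
$$X_i=\tfrac12\sqrt{pn}\,\bigl(|x_i|^2-1/p\bigr).$$
The fibers of $X$ are the orbits of $O(q)^p$. Hence $G$-invariant functions on $S$ are the same as $S_p$-invariant functions of $X$. We parametrize $\mathbf S^N$, minus its poles, by
$$(x,y)\in S\times\mathbf R\ \longmapsto\ (1+y^2/n)^{-1/2}\,(x,\ y/\sqrt n).$$
Then $(X,y)$ are coordinates on the orbit space. We multiply the metric of $\mathbf S^N$ by $n$ as well.

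**Lemma 3.1.** *As $q\to\infty$, the metric of the orbit space converges to the Euclidean metric on $V\times\mathbf R$, and the normalized volume of the orbits converges to $e^{-|X|^2-y^2/2}$. The convergence is smooth on compact sets.*

*Proof.* Let $\omega_i=p|x_i|^2=1+2\sqrt{p/n}\,X_i$ and $\omega=1+y^2/n$. The metric is
$$\omega^{-1}\sum_i\omega_i^{-1}dX_i^2+\omega^{-2}dy^2,$$
and the volume is a constant times $\omega^{-n/2}\prod_i\omega_i^{n/(2p)}$. Now expand the logarithm of the volume, using $\sum X_i=0$. ∎

The graph $y=u$ over a region of $S$ is minimal in $\mathbf S^N$ if and only if the cone over it is minimal in $\mathbf R^{N+1}$. That cone is the Euclidean graph of
$$\bar u(x)=n^{-1/2}\,|x|\,u(x/|x|),\qquad\text{and}\qquad |D\bar u|^2=u^2/n+|\nabla u|^2.$$
The minimal surface equation for $\bar u$ is therefore
$$\operatorname{div}\Bigl(\frac{\nabla u}{W}\Bigr)+\beta\frac uW=0,\qquad W=\sqrt{1+u^2/n+|\nabla u|^2},\qquad\beta=\frac{N-1}{n}.\tag{3.1}$$

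We also allow $q=\infty$. In that case, $S$ means $V$ with the measure $e^{-r^2}dX$, the operators $\operatorname{div}$ and $\Delta$ are the weighted ones, $1/n=0$, and $\beta=1$. Then (3.1) is the Euler–Lagrange equation of (2.1) for graphs.

**Lemma 3.2.** *There is a $C=C(p)$ such that, for $2\le q\le\infty$, the function $r=|X|$ on $S$ satisfies*
$$r^2/n\le C,\qquad|\nabla r|\le C,\qquad\|\nabla^2r\|\le C/r,\qquad\Delta(r^2)\le2(p-1)-4r^2$$
*(the bounds on $\nabla r$ and $\nabla^2r$ where $r>0$). Here $\|\cdot\|$ is the operator norm.*

*Proof.* The case $q=\infty$ is immediate. For finite $q$, we have $|X_i|\le C\sqrt n$, $|\nabla X_i|\le C$, and $\|\nabla^2X_i\|\le C/\sqrt n$. These give the first three bounds.

Let $P=\sum|x_i|^4$, so that $r^2=\frac{pn}4(P-1/p)$. On the unit sphere, the Laplacian of $P$ is $4(q+2)-4(N+2)P$. Hence, on $S$,
$$\Delta(r^2)=2(p-1)-4\,\frac{N+2}{n}\,r^2.\qquad∎$$

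## 4. Caps

Let
$$F=e^{-U},\qquad\rho=Fe^{-y^2/2},\qquad E=Fa,\qquad K=\rho\kappa.$$
Note that $F,\rho\le1$. By (2.2),
$$E_s=-y\,b^2F,\qquad K_s=(1+m/r^2)\,ab\,\rho.\tag{4.1}$$
Thus $E$ increases where $y<0$ and decreases where $y>0$. On an arc along which $r$ is monotone,
$$dE=-y\,|b|\,F\,|dr|.\tag{4.2}$$

Write $t=r-r_0$. We have $U''=2+m/r^2$. This is at least $2$ everywhere, at most $4$ for $t\ge0$, and at most $10$ for $t\ge-1/2$ (since $m\ge2$). Consequently,
$$2t\le U'\le4t\ \text{ and }\ e^{-2t^2}\le F\le e^{-t^2}\quad(t\ge0),\qquad\int_0^{r_0}F\ge\frac18,\qquad\int_0^\infty F\le\sqrt\pi.\tag{4.3}$$

At a turning point, $\kappa=U'(r)$. This is not $0$, since otherwise $\Gamma_d$ would be the cylinder. Hence the first and third turning points have $r>r_0$, and the neck has $r<r_0$. Similarly, $\kappa\ne0$ at any point other than the initial one where $\alpha=0$, since $\Gamma_d$ is not the plane. It follows that *having a neck, being thin, and being thick are open conditions on $d$.*

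**Lemma 4.1.** *Suppose that a solution of (2.2) has $0<\alpha<\pi/2$ and $\kappa\ge0$ at some point. Then $\alpha$ increases from that point on until it reaches $\pi/2$.*

*Proof.* While $0<\alpha<\pi/2$, the function $K$ is strictly increasing by (4.1). Thus $K$ becomes positive, and thereafter $\kappa\ge K$ is bounded away from $0$. ∎

In particular, every cap has a bulb, and $\kappa>0$ up to the bulb. Let $y_1$ and $\alpha_1$ be the values of $y$ and $\alpha$ at the point before the bulb where $r=r_0$.

**Lemma 4.2.** *We have $y_1<0$, $|y_1|\le8\tan\alpha_1$, and $d\le(r_0+8)\tan\alpha_1$.*

*Proof.* At that point, $0<\kappa=-y_1b$, so $y_1<0$. Before that point, $|y|\ge|y_1|$ and $b\ge\cos\alpha_1$. By (4.2) and (4.3),
$$\sin\alpha_1=\int_0^{r_0}|y|\,bF\,dr\ge\tfrac18|y_1|\cos\alpha_1.$$
Finally, $y_1+d\le r_0\tan\alpha_1$ because $\alpha$ is increasing. ∎

**Lemma 4.3.** *All sufficiently large $d$ are thin.*

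*Proof.* By Lemma 4.2, $\alpha_1\to\pi/2$ as $d\to\infty$. Since $E$ increases while $y<0$, the cap stays upright until it reaches $y=0$, and there $E\ge\sin\alpha_1\to1$. Thus $r\to r_0$ and $\alpha\to\pi/2$ at that point.

Hence, on any fixed interval $|y|\le L$, the cap is a graph $r=f(y)$ that converges to the cylinder. It satisfies
$$f''=(1+f'^2)\bigl(yf'-U'(f)\bigr).$$
After normalizing and passing to a subsequence, $f-r_0$ converges smoothly to a nonzero solution of $w''-yw'+4w=0$. Then $g=w'$ is a nonzero solution of
$$g''-yg'+3g=0.$$

One solution of this equation is $H=y^3-3y$, which has three zeros. If $g$ is not a multiple of $H$, then $(g/H)'=c\,e^{y^2/2}H^{-2}$ with $c\ne0$, so $g$ vanishes in each of the four components of $\{H\ne0\}$. By compactness of the set of normalized solutions, there is an $L$ such that every nonzero solution has three simple zeros in $(-L,L)$. Thus, for large $d$, the cap has at least three turning points. ∎

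**Lemma 4.4.** *There is a constant $T_0$, independent of $m$, such that if $\Gamma_d$ has a neck, then its bulb lies in $\{r\le r_0+T_0\}$.*

*Proof.* Suppose that the bulb is at $t=T$, with $T$ large, and that there is a neck. Let $\epsilon=e^{-T^2/2}$. In this proof, $c$ and $C$ are positive absolute constants.

Consider the arc $0\le t<T$ before the bulb. There $y\le t\tan\alpha$, since $y_1<0$ and $\alpha$ is increasing. Hence
$$\frac{d\alpha}{dt}=U'\tan\alpha-y\ge t\tan\alpha,$$
so $(\log a)_t\ge t$. Since $a=1$ at the bulb, it follows that $a\le\epsilon\,e^{t^2/2}$, and thus that $E\le\epsilon$ on this arc. In particular, $\sin\alpha_1\le\epsilon$. By Lemma 4.2, $y\ge-C\epsilon$ from $t=0$ onward. By (4.2) and (4.3),
$$E\le C\epsilon\quad\text{between the bulb and the neck.}\tag{4.4}$$

The neck has $t<0$, so the cap crosses $0\le t\le1$ on its way from the bulb to the neck. Call that arc $I$. On $I$, we have $a=E/F\le C\epsilon$. Thus $\alpha>3\pi/4$ and $|b|\ge1/2$ on $I$.

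Now consider the arc from the bulb to the first point where $\alpha=3\pi/4$. It precedes $I$, and $a\ge1/\sqrt2$ along it. If $y\le1$ on this arc, then $\kappa\le4T+1$, so $y$ increases by at least $c/T$ along it. Whether or not $y\le1$ there, we conclude that
$$y\ge c/T-C\epsilon\quad\text{on }I.$$
By (4.2), $E$ decreases by at least $c/T-C\epsilon$ along $I$ (with new constants). For large $T$, this contradicts (4.4), since $E>0$. ∎

Let $\mathcal A$ be the set of $d$ that are thin or critical.

**Lemma 4.5.** *$\mathcal A$ is a closed subset of $\mathbf R$.*

*Proof.* Here constants may depend on $m$. Let $d\in\mathcal A$, and let $E_b$ and $E_n$ be the values of $E$ at the bulb and at the neck. By Lemma 4.4, $E_b\ge c>0$. By (4.2), $E_b\le d\sqrt\pi$. Thus $\mathcal A$ is bounded away from $0$.

We claim that $E_n\ge c$ also. Let $y_n$ be the height of the neck. If $y_n\le0$, then $E_n\ge E_b$. Suppose instead that $y_n>0$ and that
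$$E_n<\tfrac12\min_{[r_0/2,\,r_0]}F.$$
Then the neck has $r<r_0/2$. After the neck, the cap reaches $r=r_0$ with $0<\alpha<\pi/2$, because $d$ is not thick. (In the critical case, $\alpha$ is decreasing by Lemma 4.1, so $r\to\infty$.) On the portion with $r_0/2\le r\le r_0$, we have $b\ge1/2$, so $E$ drops there by at least $cy_n$. Hence $y_n\le CE_n$. Applying (4.2) between the bulb and the neck now gives $E_b\le CE_n$. This proves the claim.

Since $y$ is increasing, $E$ has no interior minimum between the bulb and the neck. So $E\ge c$ on that whole arc.

Now let $d$ be a limit of points of $\mathcal A$. Consider the maximal arc of $\Gamma_d$ after the bulb on which $r>0$ and $\pi/2<\alpha<\pi$. By continuity, $E\ge c$ on it. Hence $a$ and $r$ are bounded away from $0$, so either the arc ends at a neck or it has infinite length.

Suppose that it has infinite length. Along it, $K$ is decreasing. If $K$ is ever negative, then $\kappa\le K\le-c$ from then on, which is impossible. Otherwise, $\alpha$ is nondecreasing, so $r$ eventually decreases at a definite rate, which is also impossible.

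Thus $\Gamma_d$ has a neck. Since thickness is open, $d$ is not thick. ∎

*Proof of Theorem 2.2.* Take $p$ large enough that $(r_0+T_0)^2<m+3$. This is possible because $r_0^2=m/2$. The assertion about bulbs then follows from Lemma 4.4.

Let $d^*$ be thin (Lemma 4.3), and let $d_0$ be the least number such that $[d_0,d^*]\subset\mathcal A$ (Lemma 4.5). All $d$ near $d_0$ have necks, so $d_0$ is a limit of smaller thick values. Hence $d_0$ is not thin.

Let $d_1$ be the infimum of the thin values in $[d_0,d^*]$. Since thinness is open, $d_1$ is not thin. Thus $[d_0,d_1]$ consists of critical values, and $d_1$ is a limit of larger thin values. ∎

From now on, we fix a $p$ for which Theorem 2.2 holds.

## 5. Vases

**Lemma 5.1.** *Let $d\in[d_0,d_1]$. After the neck, $\kappa<0$, and $\Gamma_d$ is a graph $y=h_d(r)$ defined for all large $r$. For $r\ge r_0+1$,*
$$0<h_d\le Cr^{1/2},\qquad0<h_d'\le Cr^{-1/2},$$
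*where $C$ does not depend on $d$.*

*Proof.* By Lemma 4.1, $\kappa<0$ after the neck. Hence $\alpha$ decreases and $r\to\infty$. For $r>r_0$, the inequality $\kappa<0$ says that $0<h_d'<h_d/U'$. Integrate this, using $1/U'=1/(2r)+O(r^{-3})$. The constant is uniform because $h_d(r_0+1)$ is continuous in $d$. ∎

Let $\Phi=|X|^2+y^2/2$. The Jacobi operator of (2.1) is
$$\Delta-\nabla\Phi\cdot\nabla+|A|^2+\operatorname{Hess}\Phi(\nu,\nu).$$
If $Y$ is a spherical harmonic of degree $\ell$ on $V$, then this operator takes $f(s)Y$ to $(L_\ell f)Y$, where
$$L_\ell f=\frac{(\rho f_s)_s}{\rho}+\Bigl(\kappa^2+\frac{ma^2}{r^2}+2a^2+b^2-\frac{\lambda_\ell}{r^2}\Bigr)f,\qquad\lambda_\ell=\ell(\ell+m-1).$$

The normal component of a horizontal translation is $aY$, with $Y$ of degree $1$. On a vase, $a>0$ away from the axis. This is the analog of the defining inequality for the pancakes of [IW].

**Theorem 5.2.** *Let $d\in[d_0,d_1]$ and $\ell\ge3$. Suppose that $L_\ell f=0$ on $\Gamma_d$, that $f$ is bounded near the axis, and that $\int f^2\rho\,ds<\infty$. Then $f\equiv0$.*

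*Proof.* By (2.2) and (4.1),
$$\frac{(\rho a_s)_s}{\rho}=-a\kappa^2+\Bigl(1+\frac m{r^2}\Bigr)ab^2,\qquad\frac{(\rho r_s)_s}{\rho}=-U'.$$
Therefore
$$L_\ell a=\Bigl(2-\frac{\lambda_\ell-m}{r^2}\Bigr)a,\qquad L_\ell(ra)=\frac{2m-\lambda_\ell}{r}\,a+2b^2\kappa.$$

Note that $\lambda_\ell\ge3m+6$. Before the neck, $r^2<m+3$, so $L_\ell a<0$. After the neck, $\kappa<0$, so $L_\ell(ra)<0$.

Let $r_n$ be the radius of the neck. Define $Z=a$ before the neck and $Z=ra/r_n$ after it. Since $r_s=0$ at the neck, $Z$ is $C^1$. It is positive, and $L_\ell Z<0$ on both pieces.

Let $\chi$ be a cutoff function with compact support in $0<s<\infty$. Integrating by parts, and writing $\chi f$ as $Z\cdot(\chi f/Z)$, gives
$$\int\chi_s^2f^2\rho=-\int\chi f\,L_\ell(\chi f)\,\rho\ \ge\ \int\frac{-L_\ell Z}{Z}\,\chi^2f^2\rho.$$
We can let $\chi\to1$ in such a way that the left side tends to $0$. Near the axis, this is because $\rho=O(s^m)$ with $m\ge2$. At infinity, it is because $\int f^2\rho<\infty$. Hence $f\equiv0$. ∎

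## 6. Behavior as $q\to\infty$

In this section, we solve (3.1) on $\Omega=\{r\ge R\}\subset S$, with estimates that do not depend on $q$. Constants $C$ depend only on $p$, and constants $C_R$ may also depend on $R$. We assume that $q$ is large, so that $\beta\le5/4$ and $\partial\Omega$ is smooth.

Fix $\eta\in(0,1/10)$. We say that a function $u$ on a region in $\Omega$ is **flat** if
$$|u|\le\eta r\qquad\text{and}\qquad|\nabla u|\le\eta.$$

**Lemma 6.1.** *Suppose that $\eta$ is sufficiently small and that $R$ is sufficiently large, both depending only on $p$. Let $q\le\infty$. Then the linearization of (3.1) at any flat function is coercive on $H^1_0$. Furthermore, two flat solutions of (3.1) on $\Omega$, or on $\{R\le r\le R+1\}$, are equal if they have the same boundary values.*

*Proof.* Let $w\in H^1_0$. By Lemma 3.2, $\Delta(r^2)\le-3r^2$ on $\Omega$. Hence
$$3\int r^2w^2\le-\int w^2\Delta(r^2)\le C\int r\,|w|\,|\nabla w|,$$
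and so
$$\int r^2w^2\le C\int|\nabla w|^2.\tag{6.1}$$

Write (3.1) as $\operatorname{div}\mathbf A(u,\nabla u)+B(u,\nabla u)=0$, and let $\xi$ denote the gradient variable. At a flat function, $u^2/n\le C\eta^2$, so
$$\mathbf A_\xi\ge(1-C\eta^2)\,I,\qquad|\mathbf A_u|+|B_\xi|\le3\eta^2r,\qquad|B_u|\le2.$$
Thus the quadratic form of the linearization is at least
$$(1-C\eta^2)\int|\nabla w|^2-3\eta^2\int r|w||\nabla w|-2\int w^2.$$
By (6.1), this is at least $\frac12\int|\nabla w|^2$ if $\eta$ is small and $R$ is large.

The flat functions form a convex set. Hence the difference of two flat solutions satisfies an average of such linearized equations, and the average is also coercive. (If $q=\infty$, flat functions belong to the weighted space $H^1$.) ∎

We fix such an $\eta$. Let $S_R=\{X\in V:|X|=R\}$.

**Theorem 6.2.** *There is an $\eta'\in(0,\eta)$ such that, for each sufficiently large $R$, there is a $\delta_0>0$ with the following property. Let $\mathcal B$ be the set of $S_p$-invariant functions on $S_R$ that are within $\delta_0$, in $C^{2,1/2}$, of a constant in $[0,\eta'R]$. Then for all large $q\le\infty$ and all $\varphi\in\mathcal B$, equation (3.1) has a unique flat solution on $\Omega$ with boundary values $\varphi$. That solution is invariant.*

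*Proof.* First suppose that $q<\infty$. We claim that every solution $u$ with boundary values in $\mathcal B$ is flat.

In nondivergence form, (3.1) is $\mathcal Lu=0$, where
$$\mathcal Lw=\Delta w-\frac{\nabla^2w(\nabla u,\nabla u)}{W^2}+\Bigl(\beta-\frac{|\nabla u|^2}{nW^2}\Bigr)w.$$
The coefficient of $w$ lies in $[0,5/4]$. Thus, by Lemma 3.2,
$$\mathcal L(r-R)\le\mathcal Lr\le C/r-\tfrac34r\le-r/2$$
on $\Omega$, whatever $u$ may be. Since $r$ is a positive strict supersolution, $\mathcal L$ satisfies the maximum principle on $\Omega$.

Extend $\varphi$ to an invariant function $\tilde\varphi$ that equals the nearby constant for $r\ge R+1$ and is within $C_R\delta_0$ of it in $C^2$. By Lemma 3.1,
$$|\mathcal L\tilde\varphi|\le2\eta'R+C_R\delta_0\le\tfrac52\eta'r$$
if $\delta_0$ is small. Hence
$$|u-\tilde\varphi|\le5\eta'(r-R).$$
It follows that $|u|\le C\eta'r$ on $\Omega$. It also follows that $|D\bar u|\le C\eta'$ on $\partial\Omega$ for large $q$.

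The function $|D\bar u|$ is homogeneous of degree $0$, so it attains its maximum. Each directional derivative of $\bar u$ satisfies the strong maximum principle, because $\bar u$ solves the Euclidean minimal surface equation. Applying this to the direction of $D\bar u$ at a maximum point shows that the maximum is attained on the boundary. Thus $|\nabla u|\le C\eta'$ everywhere. Taking $\eta'$ small proves the claim.

Now apply the continuity method to the boundary values $\tau\varphi$, $0\le\tau\le1$, starting from $u=0$. Openness follows from Lemma 6.1. Closedness follows from the claim, since for fixed $q$ a $C^1$ bound implies a $C^{2,1/2}$ bound [GT, Chapters 6 and 13]. Uniqueness, and therefore invariance, follows from Lemma 6.1.

Finally, let $q\to\infty$, and regard the solutions as functions of $X$. They are locally uniformly Lipschitz. By Lemma 3.1, they solve equations on $V$ whose coefficients converge smoothly on compact sets. By interior estimates, a subsequence converges locally uniformly on $\{|X|\ge R\}$, and smoothly in the interior, to a flat solution for $q=\infty$. That solution is unique by Lemma 6.1. ∎

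Let $\mathcal O_q(\varphi)\in C^{2,1/2}(S_{R+1})$ be the restriction of the solution in Theorem 6.2 to $S_{R+1}$.

**Corollary 6.3.**

1. *Each $\mathcal O_q$ is continuous with respect to uniform convergence in $\mathcal B$.*
2. *As $q\to\infty$, $\mathcal O_q\to\mathcal O_\infty$ uniformly on $\mathcal B$.*
3. *$\mathcal O_\infty$ is $C^1$ in the interior of $\mathcal B$. Its derivative takes $\psi$ to the restriction to $S_{R+1}$ of the $H^1$ solution of the linearized equation with boundary values $\psi$. The derivative is a compact operator.*

*Proof.* The set $\mathcal B$ is precompact in $C^2$. Hence (1) and (2) follow from uniqueness and from the compactness argument at the end of the preceding proof.

For (3), suppose that $\varphi_j\ne\varphi_j'$ both converge to $\varphi$. Let $w_j$ be the difference of the corresponding solutions, divided by $\|\varphi_j-\varphi_j'\|$. Then $w_j$ solves an averaged linearized equation as in Lemma 6.1. By coercivity, the $w_j$ are bounded in $H^1$.

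Pass to a subsequence along which their boundary values converge in $C^2$. The coefficients of their equations converge locally to those of the linearization at $\varphi$. So the $w_j$ converge weakly to the unique $H^1$ solution of the linearized problem with the limiting boundary values. By interior estimates, the convergence is smooth near $S_{R+1}$.

Thus $\mathcal O_\infty$ is strictly differentiable at each interior point, and hence is $C^1$. Compactness of the derivative follows from interior estimates. ∎

## 7. Existence

Choose $R$ large enough that the results of §6 apply, that $R-1>\sqrt{m+3}$, and that $U'(r)>r\ge3$ for $r\ge R$. By Lemma 5.1, we can also require that
$$h_d<\tfrac12\eta'r\quad\text{and}\quad h_d'<\tfrac12\eta\qquad(r\ge R-1,\ d_0\le d\le d_1).\tag{7.1}$$

Let $J=[d_-,d_+]$ be a slightly larger interval than $[d_0,d_1]$, with $d_-$ thick and $d_+$ thin. If $J$ is close enough to $[d_0,d_1]$, then each $\Gamma_d$ with $d\in J$ has a neck, and it continues from the neck as an increasing graph $y=h_d(r)$ out to $r=R+1$. Moreover, $h_d>0$ and (7.1) hold on $[R-1,R+1]$, and the bulb lies in $\{r<R-1\}$.

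Let $g_d$ be the flat solution on $\{r\ge R\}$, for $q=\infty$, with the constant boundary value $h_d(R)$. By uniqueness, it is a function of $r$. Define
$$\mu(d)=h_d(R+1)-g_d(R+1).$$
This is a continuous function of $d\in J$.

**Lemma 7.1.** *If $d\in J$ is thin, thick, or critical, then $\mu(d)>0$, $\mu(d)<0$, or $\mu(d)=0$, respectively. In the last case, $h_d=g_d$.*

*Proof.* Consider two solutions of (2.2) that are graphs over an interval in $\{r\ge R\}$, with angles in $[-\pi/4,\pi/4]$. Let $D$ be the difference of their heights, and let $\Theta$ be the difference of their angles. Since $d\alpha/dr=U'\tan\alpha-y$, we have
$$D'=\sigma\Theta,\qquad\Theta'=U'\sigma\Theta-D,\qquad\text{where }1\le\sigma\le2.$$
If $\Theta>0$ and $D\le\Theta$, then $\Theta'\ge2\Theta\ge D'>0$. Thus:

$(*)$ *If $\Theta>0$ and $D\le\Theta$ at one point, then these inequalities persist, $D$ increases, and $\Theta$ grows exponentially, until one of the angles leaves $[-\pi/4,\pi/4]$.*

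We first show that $g_d'>0$. If not, then $g_d>0$ at the first point where $g_d'\le0$. Just after that point, $(*)$ applies to the plane minus $g_d$. This contradicts $|g_d'|\le\eta$.

There are now three cases.

If $h_d'(R)=g_d'(R)$, then $\Gamma_d$ follows the graph of $g_d$ forever. So $d$ is critical and $\mu(d)=0$.

If $h_d'(R)<g_d'(R)$, apply $(*)$ to $g_d-h_d$. Then $\mu(d)<0$, and the angle of $\Gamma_d$ stays below that of $g_d$ until it reaches $-\pi/4$. So $d$ is thick.

If $h_d'(R)>g_d'(R)$, apply $(*)$ to $h_d-g_d$. Then $\mu(d)>0$, and the angle of $\Gamma_d$ stays positive until it reaches $\pi/4$. At that point, $y\le r<U'$, so $\kappa>0$. By Lemma 4.1, $d$ is thin. ∎

Let $\mathbf D=\{X\in V:|X|\le R+1\}$. For $d\in J$, the portion of $\Gamma_d$ up to $r=R+1$ generates a disk $\Sigma_d$. It is embedded because $y$ increases along $\Gamma_d$.

Choose an $O(V)$-equivariant parametrization $\Psi_d:\mathbf D\to\Sigma_d$ and an equivariant transverse vectorfield $\zeta_d$, both smooth in $d$, such that
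$$\Psi_d(X)=(X,h_d(|X|))\quad\text{and}\quad\zeta_d=\partial_y\qquad\text{for }|X|\ge R-1.$$
For a small function $v$ on $\mathbf D$, let $H_q(d,v)$ be the weighted mean curvature of $\Psi_d+v\zeta_d$ with respect to the metric and weight in Lemma 3.1.

All function spaces below consist of $S_p$-invariant functions. Define a map from a neighborhood of $0$ in $C^{2,1/2}(\mathbf D)\times\mathbf R$ to $C^{0,1/2}(\mathbf D)\times\mathbf R\times C^{2,1/2}(S_{R+1})$ by
$$\mathcal F_{q,d}(v,c)=\Bigl(H_q(d,v),\ \ v(0),\ \ (h_d+v)|_{S_{R+1}}-\mathcal O_q\bigl((h_d+v)|_{S_R}\bigr)-\mu(d)-c\Bigr).$$
Then $\mathcal F_{\infty,d}(0,0)=0$. By Corollary 6.3, $\mathcal F_{\infty,d}$ is $C^1$, and its derivative is jointly continuous in $(d,v,c)$. Let $\mathcal D_d$ be the derivative at $(0,0)$.

**Lemma 7.2.** *If $d\in[d_0,d_1]$, then $\mathcal D_d$ is invertible.*

*Proof.* Up to a compact operator, $\mathcal D_d$ is the sum of an elliptic Dirichlet problem and the zero map $\mathbf R\to\mathbf R$. So it is Fredholm of index $0$.

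Suppose that $(v,c)$ is in the kernel. The formula for $\mathcal D_d$ commutes with $O(V)$, so we may treat each spherical harmonic degree $\ell$ separately.

There are no $S_p$-invariant harmonics of degree $1$ or $2$. Indeed, $V$ has no nonzero invariant linear form, and its only invariant quadratic forms are the multiples of $|X|^2$.

For $\ell=0$, the function $v$ is a regular radial solution of a linear elliptic equation with $v(0)=0$. Hence $v=0$, and therefore $c=0$.

For $\ell\ge3$, let $w$ be the $H^1$ solution on $\{r\ge R\}$ of the linearization of (3.1) at $h_d$, with $w=v$ on $S_R$. The third component of the equation says that $w=v$ on $S_{R+1}$ too. By Lemma 6.1, $w=v$ on the annulus between the two spheres. Thus $v\zeta_d$ and $w\,\partial_y$ fit together, and their normal component is a Jacobi field on the entire vase. It is square integrable with respect to the weight. By Theorem 5.2, it vanishes. ∎

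Shrink $J$, keeping $d_-$ thick and $d_+$ thin, so that $\mathcal D_d$ is invertible for every $d\in J$.

We can now complete the proof.

*Proof of Theorem 1.1.* Let $B_\delta$ be the closed ball of radius $\delta$ about $0$ in $C^{2,1/2}(\mathbf D)\times\mathbf R$. Define
$$T_{q,d}(v,c)=(v,c)-\mathcal D_d^{-1}\mathcal F_{q,d}(v,c).$$
Choose $\delta$ small enough that $T_{\infty,d}$ maps $B_\delta$ into $B_{\delta/2}$ for every $d\in J$, and that
$$\delta<\min\{\mu(d_+),\ -\mu(d_-)\}.\tag{7.2}$$
This is possible by Lemma 7.1. By Lemma 3.1 and Corollary 6.3, $\mathcal F_{q,d}\to\mathcal F_{\infty,d}$ uniformly on $J\times B_\delta$. Hence, for all large $q$, each $T_{q,d}$ maps $B_\delta$ into itself.

Let $\pi:\mathbf R\to J$ be the nearest point projection, and consider the map
$$(d,v,c)\longmapsto\bigl(\pi(d-\mu(d)-c),\ T_{q,d}(v,c)\bigr)$$
from $J\times B_\delta$ to itself. Give $B_\delta$ the $C^{2,1/4}$ topology. Then $J\times B_\delta$ is compact and convex. The map is continuous, by Corollary 6.3(1) and because Lemma 7.2 holds equally with Hölder exponent $1/4$. By Schauder's theorem, it has a fixed point $(d,v,c)$.

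By (7.2), the map moves both endpoints of $J$ inward. So $d$ is an interior point of $J$, and therefore $\mu(d)+c=0$. Since $\mathcal F_{q,d}(v,c)=0$, we conclude that
$$H_q(d,v)=0,\qquad v(0)=0,\qquad(h_d+v)|_{S_{R+1}}=\mathcal O_q\bigl((h_d+v)|_{S_R}\bigr).$$

Let $M_{\rm in}\subset\mathbf S^N$ be the preimage of the disk $\Psi_d+v\zeta_d$. For large $q$, it consists of principal orbits, so it is minimal by §3. Let $M_{\rm out}$ be the graph over $\{r\ge R\}\subset S$ given by Theorem 6.2, with boundary values $(h_d+v)|_{S_R}$.

Over $\{R\le r\le R+1\}$, both are graphs of solutions of (3.1), with the same boundary values. Both solutions are flat, by (7.1), if $\delta$ is small and $q$ is large. By Lemma 6.1, they coincide. Hence
$$M=M_{\rm in}\cup M_{\rm out}$$
is a closed, smooth, $G$-invariant minimal hypersurface. It is embedded, since for small $\delta$ the hypersurface $M_{\rm in}$ is embedded and meets $\{r\ge R\}$ only in that graph.

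Where $r\le R+1$, the unit vectors $x_i/|x_i|$ are defined. They identify both $M_{\rm in}$ and $S\cap\{r\le R+1\}$ with $\mathbf D\times(\mathbf S^{q-1})^p$. The resulting diffeomorphism agrees with the projection $(x,y)\mapsto x$ over $\{R\le r\le R+1\}$. Thus it extends, by that projection, to a diffeomorphism from $M$ to $S$.

The only $G$-invariant equator is $\{y=0\}$. But $M$ contains the orbit $(X,y)=(0,-d)$, so it is not an equator. This proves (1) and (2).

To prove (3), fix $P$. All but finitely many of the integers that are divisible by a prime in $[p_0,P]$ occur in (1). Those integers have density
$$1-\prod_{p_0\le p\le P,\ p\text{ prime}}(1-1/p),$$
which tends to $1$ as $P\to\infty$. ∎

**Remark 7.3.** It is natural to try to reach the remaining large dimensions by splitting $\mathbf R^N$ into $p$ factors of slightly unequal sizes. The limiting functional is still (2.1), but the symmetry $S_p$ is lost. One would then need Theorem 5.2 for $\ell=1$ and $\ell=2$. We have not proved it in those cases.
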